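\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[bookmarks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dq}{/\!\!/}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{On commensurated subgroups of non-uniform $S$-arithmetic groups}
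\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Margulis and Zimmer conjectured that the infinite commensurated subgroups of a higher rank $S$-arithmetic group are the obvious ones. Shalom, Venkataramana and Willis recently proved this for isotropic groups over number fields whose archimedean rank is at least $2$. In this paper, we remove the assumption on the archimedean rank. This settles the conjecture for $SL_2(\Z[1/p])$, and more generally for all non-uniform $S$-arithmetic groups in characteristic zero. We also obtain a new case of the Greenberg--Shalom question on commensurators. Finally, we describe the homomorphisms from these groups to totally disconnected groups.
\end{abstract}

\section{Introduction}
\begin{definition}
Two subgroups of a group are \emph{commensurable} if their intersection has finite index in each of them. A subgroup $\Lambda$ is \emph{commensurated} by a subgroup $\Gamma$ if $\gamma\Lambda\gamma^{-1}$ is commensurable with $\Lambda$ for every $\gamma\in\Gamma$.
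\end{definition}

Normal subgroups are commensurated, and in higher rank lattices they are described by Margulis' normal subgroup theorem. There are other examples, such as $SL_n(\Z)$ in $SL_n(\Z[1/p])$. To put this one in general form, let $K$ be a number field with ring of integers $\cO$ and set of archimedean places $S_\infty$. Let $\bG\subset SL_d$ be a connected, simply connected, absolutely almost simple $K$-group. If $S\supset S_\infty$ is a set of places, we denote by $\cO_S$ the ring of $S$-integers and we set $\rank_S\bG=\sum_{w\in S}\rank_{K_w}\bG$. A subgroup of $\bG(K)$ is \emph{$S$-arithmetic} if it is commensurable with $\bG(\cO_S)$.

\begin{definition}[\cite{SW}]
An $S$-arithmetic group $\Gamma$ has a \emph{standard description of commensurated subgroups} if every infinite subgroup of $\Gamma$ commensurated by $\Gamma$ is $S'$-arithmetic for some $S_\infty\subset S'\subset S$.
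\end{definition}

In the late 1970s, Margulis and Zimmer conjectured that this holds whenever $\rank_S\bG\geq2$ (see \cite[Section 1]{SW}). Venkataramana proved it for $\bG(\Z)$ when $\rank_\Q\bG\geq 2$ (\cite{Ven87}). Shalom and Willis proved it for all split groups, except for $SL_2$ over $\Q$ or over an imaginary quadratic field (\cite[Thm.~1.3]{SW}). Recently, Shalom, Venkataramana and Willis treated all $K$-isotropic groups with $\rank_{S_\infty}\bG\geq2$ (\cite[Thm.~4]{SVW}). They leave open the case $\rank_{S_\infty}\bG=1$, and single out the group $SL_2(\Z[1/p])$. Our main result covers this case.

\begin{mainthm}\label{thm:main}
Assume that $\bG$ is $K$-isotropic, and let $S\supset S_\infty$ be a set of places, finite or not, with $\rank_S\bG\geq2$. Then every $S$-arithmetic subgroup of $\bG(K)$ has a standard description of commensurated subgroups.
\end{mainthm}

Thus a commensurated subgroup of $SL_2(\Z[1/p])$ is finite, commensurable with $SL_2(\Z)$, or of finite index. The theorem also applies to $SL_2(\Q)$, to the $S$-arithmetic extensions of the Bianchi groups, and to $Spin(n,1)(\Z[1/p])$. For finite $S$, isotropy means that $\Gamma$ is a non-uniform lattice in $\prod_{w\in S}\bG(K_w)$.\medskip

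In the new case, $\bG(\cO)$ is a lattice of rank one, so it has many infinite normal subgroups of infinite index. The problem then becomes an instance of a question of Greenberg and Shalom, who asked whether a discrete Zariski dense subgroup of a simple Lie group with dense commensurator has to be an arithmetic lattice (see \cite{BFML}). The answer is positive for normal subgroups of lattices, by work of Fisher, Mj and van Limbeek (\cite{FML}). We deduce Theorem \ref{thm:main} from the following statement, in which $\Lambda$ is not assumed to be finitely generated or normal in a lattice.

\begin{mainthm}\label{thm:comm}
Assume that $\bG$ is $K$-isotropic and that $S\supset S_\infty$ contains a finite place. Let $\bU$ be the unipotent radical of a minimal parabolic $K$-subgroup. If a Zariski dense subgroup $\Lambda$ of $\bG(K)$ is commensurated by a finite index subgroup of $\bU(\cO_S)$, then $\Lambda$ contains a finite index subgroup of $\bG(\cO)$.
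\end{mainthm}

The plan of the proof resembles that of Dumas' proof of Ozawa's property $(TTT)$ for higher rank groups (\cite{Dumas,Ozawa}). There, an almost invariant kernel is first controlled on some root subgroups. A Mautner lemma, with almost invariance in place of invariance, then carries the control to the subgroups contracted by a diagonal element, and these generate the group. Dumas also recasts the problem as the boundedness of a length. We work with the length which measures the index of $\Lambda\cap\gamma\Lambda\gamma^{-1}$ in $\Lambda$, and ``almost invariant'' now means ``with relatively compact orbit'' in a completion of $\Gamma$. No result of \cite{Dumas} is needed.

It is already known that this length is bounded on $\bU(\cO)$ (\cite{SW,SVW}). Two steps are new. We first show that $\Lambda$ contains a finite index subgroup of $\bU(\cO)$ (Proposition \ref{prop:unip}). This is not enough in rank one, where unipotent subgroups may generate a subgroup of infinite index. We then map the completion onto $\bG(K_v)$ for a finite place $v$, and show that the Mautner lemma applies to a set of elements whose closure contains the kernel (Proposition \ref{prop:normalises}). For this we use a conjugation identity from Serre's solution of the congruence subgroup problem for $SL_2$ (\cite{Serre}).\medskip

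Finally, Section \ref{sec:appl} gives applications to commensurators of Fuchsian groups and to homomorphisms into totally disconnected groups. Our method needs unipotent elements of infinite order, so it says nothing about anisotropic groups or about function fields.

\section{Related notions}
\subsection{Completions and the index length}
We abbreviate ``totally disconnected locally compact'' to t.d.l.c. Let $H$ be a t.d.l.c.\ group and $V$ a compact open subgroup. Set
$$\ell_V(h)=\log[V:V\cap hVh^{-1}]+\log[V:V\cap h^{-1}Vh].$$
The inequality $[V:V\cap V'']\leq[V:V\cap V']\,[V':V'\cap V'']$ shows that $\ell_V(gh)\leq\ell_V(g)+\ell_V(h)$. It also shows that $\ell_V-\ell_{V'}$ is bounded for any other compact open subgroup $V'$.

\begin{lem}\label{lem:length}
\begin{enumerate}[label=(\roman*)]
\item If $\ell_V(h^n)=o(n)$, then $\ell_V$ is bounded on $\langle h\rangle$.
\item If $\ell_V$ is bounded on a subgroup $\Delta$ of $H$, then $\Delta$ normalises a compact open subgroup of $H$.
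\end{enumerate}
\end{lem}
\begin{proof}
(i) The scale of $h$ is the minimum of $[hV'h^{-1}:hV'h^{-1}\cap V']$ over all compact open subgroups $V'$. By \cite[Thm.~7.7]{Moller}, it equals $\lim_n[h^nVh^{-n}:h^nVh^{-n}\cap V]^{1/n}$. Hence $h$ and $h^{-1}$ have scale $1$. This is equivalent to $h$ normalising some compact open subgroup $V'$ (\cite{Willis94,Willis01}, see \cite[Thm.~2.2]{SW}), and then $\ell_{V'}$ vanishes on $\langle h\rangle$.

(ii) By the theorem of Schlichting and Bergman--Lenstra (\cite{Schlichting}, \cite[Thm.~6]{BL}), a uniform bound on the indices $[V:V\cap\delta V\delta^{-1}]$, $\delta\in\Delta$, implies that $\Delta$ normalises a subgroup commensurable with $V$. The closure of this subgroup is compact and open.
\end{proof}

Let $\Lambda$ be a commensurated subgroup of a countable group $D$. The closure $D\dq\Lambda$ of the image of $D$ in the symmetric group of $D/\Lambda$ is a second countable t.d.l.c.\ group (see \cite[Section 3]{SW}). The stabiliser of the trivial coset is a compact open subgroup whose preimage in $D$ is $\Lambda$. Thus the preimage of any compact open subgroup is commensurable with $\Lambda$. A subset of $D$ has relatively compact image if and only if it is covered by finitely many cosets of $\Lambda$.

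\subsection{Contraction groups}
A locally compact group is \emph{locally elliptic} if each of its compact subsets lies in a compact subgroup. This passes to closed subgroups. By a theorem of Platonov, a locally compact group $N$ has a largest closed normal locally elliptic subgroup $\Rad(N)$, and $\Rad(N/\Rad(N))$ is trivial (see \cite[Section 4.D]{CH}).

If $a$ is an element or an automorphism of a t.d.l.c.\ group $H$, its contraction group is
$$\con(a)=\{x\in H\mid a^nxa^{-n}\to1\textrm{ as }n\to+\infty\}.$$

\begin{lem}\label{lem:con}
Let $a$ be an automorphism of a second countable t.d.l.c.\ group $H$.
\begin{enumerate}[label=(\roman*)]
\item The closure of $\con(a)$ is locally elliptic.
\item Let $C$ be a closed normal subgroup with $aCa^{-1}=C$. If $a$ contracts every element of $H/C$, then $H=\con(a)C$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $V$ be a tidy subgroup for $a$ (\cite[Thm.~1]{Willis94}), and set $V_m=\bigcap_{n\geq m}a^{-n}Va^n$. By tidiness, the increasing union of the compact groups $V_m$ is closed. By Baire's theorem, $V_m$ is open in this union for large $m$, so the union is locally elliptic. It contains $\con(a)$.

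(ii) This is a special case of \cite[Thm.~3.8]{BW}.
\end{proof}

\subsection{Arithmetic groups}
From now on, $\bG$ is $K$-isotropic. It is then isotropic over every completion, so $\rank_S\bG\geq 2$ as soon as $S$ contains a finite place. Let $\mathbf T$ be a maximal $K$-split torus and $\mathbf Z$ its centraliser. Let $\bP^\pm=\mathbf Z\bU^\pm$ be opposite minimal parabolic $K$-subgroups, with unipotent radicals $\bU^\pm$. The product map $\bU^-\times\mathbf Z\times\bU^+\to\bG$ is an open immersion defined over $K$, whose image is the \emph{big cell}. We use the following classical facts.

\begin{enumerate}[label=(A\arabic*)]
\item\label{A:basic} If $S$ is finite, an $S$-arithmetic group is finitely generated, Zariski dense and commensurated by $\bG(K)$. The groups $\bG$ and $\bU^\pm$ have strong approximation: their $K$-points are dense in their finite adelic points (\cite[Ch.~4, 5 and 7]{PR}).
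\item\label{A:nst} If $S$ is finite and $\rank_S\bG\geq2$, an infinite normal subgroup of an $S$-arithmetic group has finite index (\cite[Ch.~VIII, Thm.~2.6]{Margulis}).
\item\label{A:lmr} Under the same assumptions, the word metric of an $S$-arithmetic group is quasi-isometric to the metric induced from $\prod_{w\in S}\bG(K_w)$ (\cite[Thm.~A]{LMR}). In particular, if $u$ is a unipotent element of this group, $u^n$ has word length $O(\log n)$.
\item\label{A:local} For a finite place $w$, the group $\bG(K_w)$ is generated by $\bU^+(K_w)$ and $\bU^-(K_w)$, and its proper normal subgroups are central (\cite[Ch.~I, 1.5 and 2.3]{Margulis}). Its proper open subgroups are compact (\cite{Prasad}). For almost all $w$, the compact subgroup $\bG(\cO_w)$ is maximal (\cite[Ch.~3]{PR}).
\item\label{A:h2} For a finite place $w$, the continuous cohomology group $H^2(\bG(K_w),\R)$ vanishes (\cite[Ch.~X, Section 2]{BoW}).
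\end{enumerate}

We also need the following generation theorem. It is due to Vaserstein for $SL_2$, to Raghunathan in $K$-rank at least $2$ and to Venkataramana in $K$-rank $1$. It is usually stated for congruence subgroups of $\bU^\pm(\cO_S)$, but every finite index subgroup of $\bU^\pm(\cO_S)$ contains one of these.

\begin{theorem}[\cite{Vaserstein,Rag92,Ven94}]\label{thm:RV}
Let $S$ be finite with $\rank_S\bG\geq2$. For any pair of opposite minimal parabolic $K$-subgroups, a finite index subgroup of $\bU^+(\cO_S)$ and a finite index subgroup of $\bU^-(\cO_S)$ generate a finite index subgroup of $\bG(\cO_S)$.
\end{theorem}

\begin{coro}\label{coro:RV}
Let $S$ be finite with $\rank_S\bG\geq2$. If a Zariski dense subgroup $\Theta$ of $\bG(K)$ contains a finite index subgroup of $\bU^+(\cO_S)$, then it contains a finite index subgroup of $\bG(\cO_S)$.
\end{coro}
\begin{proof}
The condition that $g\bP^+g^{-1}$ is opposite to $\bP^+$ defines a nonempty Zariski open set, so it holds for some $\theta\in\Theta$. Since $\theta$ commensurates $\bG(\cO_S)$, the group $\Theta$ contains a finite index subgroup of $(\theta\bU^+\theta^{-1})(\cO_S)$. Apply Theorem \ref{thm:RV} to this pair of parabolic subgroups.
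\end{proof}

\begin{lem}\label{lem:dense}
An infinite subgroup $\Lambda$ of $\bG(K)$ commensurated by an $S$-arithmetic group $\Gamma$ is Zariski dense.
\end{lem}
\begin{proof}
The identity component of the Zariski closure of $\Lambda$ has positive dimension and depends only on the commensurability class of $\Lambda$. It is therefore normalised by $\Gamma$, hence by $\bG$, which is almost simple.
\end{proof}

\section{The unipotent subgroups \texorpdfstring{$\bU^\pm(\cO)$}{U(O)}}
In this section, $S$ is finite, $\rank_S\bG\geq2$, and $\Gamma$ is a finite index subgroup of $\bG(\cO_S)$. We set
$$\Gamma_0=\Gamma\cap\bG(\cO),\qquad\Gamma^\pm=\Gamma\cap\bU^\pm(K),\qquad\Delta^\pm=\Gamma\cap\bU^\pm(\cO).$$
The groups $\Delta^\pm$ are finitely generated and nilpotent. The first two lemmas come from \cite[Prop.~6.10]{SW} and \cite[Sections 2 and 3]{SVW}, and we include their proofs.

\begin{lem}\label{lem:bounded}
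For any homomorphism $\varphi$ from $\Gamma$ to a t.d.l.c.\ group, $\varphi(\Delta^+)$ normalises a compact open subgroup. In particular, if $\Lambda<\bG(K)$ is commensurated by $\Gamma$, then $\Delta^+$ normalises a subgroup of $\langle\Gamma,\Lambda\rangle$ commensurable with $\Lambda$. The same holds for $\Delta^-$.
\end{lem}
\begin{proof}
The length $\ell=\ell_V\circ\varphi$ is at most a constant times the word length of $\Gamma$. By \ref{A:lmr}, $\ell(u^n)=O(\log n)$ for $u\in\Delta^+$, so $\ell$ is bounded on $\langle u\rangle$ by Lemma \ref{lem:length}(i). As $\Delta^+$ is polycyclic, it is a product $\langle u_1\rangle\cdots\langle u_r\rangle$. Hence $\ell$ is bounded on $\Delta^+$ and Lemma \ref{lem:length}(ii) applies. For the second assertion, map $\Gamma$ to $\langle\Gamma,\Lambda\rangle\dq\Lambda$.
\end{proof}

\begin{lem}\label{lem:integral}
If $\Lambda<\bG(K)$ is infinite and commensurated by $\Gamma$, then $\Lambda\cap\Gamma_0$ is infinite.
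\end{lem}
\begin{proof}
By Lemma \ref{lem:bounded}, we may assume that $\Delta^+$ normalises $\Lambda$. Suppose that $\Lambda\cap\Gamma_0$ is finite, and let $\lambda\in\Lambda$. For $\delta$ in the finite index subgroup $\Delta^+\cap\lambda^{-1}\Gamma_0\lambda$ of $\Delta^+$, we have
$$(\lambda\delta\lambda^{-1})\delta^{-1}=\lambda(\delta\lambda^{-1}\delta^{-1})\in\Gamma_0\cap\Lambda.$$
So $\lambda$ has finitely many conjugates under $\Delta^+$, and it commutes with a finite index subgroup of $\Delta^+$. This subgroup is Zariski dense in $\bU^+$. Thus $\bU^+$ centralises $\Lambda$, hence $\bG$ by Lemma \ref{lem:dense}, which is absurd.
\end{proof}

Until the end of Section \ref{sec:oneprime}, we assume that $S=S_\infty\cup\{v\}$ with $v$ a finite place. Let $\varpi\in\cO$ generate a positive power of the prime ideal of $v$, so that $\varpi$ is a unit of $\cO_S$. Let $\mu$ be a cocharacter of $\mathbf T$ whose weights on the Lie algebra of $\bU^+$ are positive. We fix a positive power $a$ of $\mu(\varpi)$ which lies in $\Gamma$. Then $a$ commutes with $\mathbf Z$ and normalises $\bU^\pm$. The eigenvalues of $\Ad(a)$ on the Lie algebra of $\bU^+$ are positive powers of $\varpi$, and those on the Lie algebra of $\bU^-$ are negative powers. In particular, $a^{\pm1}$ contracts $\bU^\pm(K_v)$.

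\begin{prop}\label{prop:unip}
If $\Lambda<\Gamma_0$ is infinite and commensurated by $\Gamma$, then $\Lambda\cap\Delta^\pm$ has finite index in $\Delta^\pm$.
\end{prop}
\begin{proof}
The two cases are symmetric, so we treat $\Delta=\Delta^+$. Let $\varphi:\Gamma\to\Gamma\dq\Lambda$ be the natural map, and consider the elements which are almost invariant under $\Delta$:
$$E=\left\{\gamma\in\Gamma\mid\{\varphi(\delta\gamma\delta^{-1})\mid\delta\in\Delta\}\textrm{ is relatively compact}\right\}.$$
This is a subgroup of $\Gamma$. By Lemma \ref{lem:bounded}, $\varphi(\Delta)$ normalises a compact open subgroup $V$. So $E$ contains $\Lambda'=\varphi^{-1}(V)$, which is commensurable with $\Lambda$ and hence Zariski dense.

We claim that $\Gamma^+$ normalises $E$. Let $x\in\Gamma^+$ and $\gamma\in E$. Since $x$ normalises $\bU^+$ and commensurates $\Gamma_0$, it commensurates $\Delta$. So there is a finite set $F$ with $\Delta\subset Fx\Delta x^{-1}$. If $\delta=fx\delta'x^{-1}$ with $f\in F$ and $\delta'\in\Delta$, then
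$$\delta(x\gamma x^{-1})\delta^{-1}=(fx)(\delta'\gamma\delta'^{-1})(fx)^{-1}.$$
The images of these elements stay in a compact set, which proves the claim.\medskip

Therefore $E$ is normalised by $\Theta=\langle\Lambda',\Gamma^+\rangle$. By Corollary \ref{coro:RV}, $\Theta$ has finite index in $\Gamma$. The normal subgroup $E\cap\Theta$ of $\Theta$ contains $\Lambda'$, so it has finite index by \ref{A:nst}. In particular, $a^k\in E$ for some $k\geq1$.

Consider the morphism
$$c:\bU^+\to\bU^+,\qquad c(u)=ua^ku^{-1}a^{-k}.$$
Since $a^k\in E$, the set $c(\Delta)\subset\Gamma^+$ is covered by finitely many cosets of $\Lambda$. Hence it is covered by finitely many cosets of $\Lambda\cap\Gamma^+=\Lambda\cap\Delta$.

Now view $\bU^+$ as a unipotent $\Q$-group by restriction of scalars. Its arithmetic subgroup $\Delta$ is Zariski dense. The differential of $c$ at the identity is $1-\Ad(a^k)$, which is invertible because $\varpi$ is not a root of unity. So $c$ is dominant and $c(\Delta)$ is Zariski dense. As the group is irreducible, $\Lambda\cap\Delta$ is Zariski dense as well. A Zariski dense subgroup of an arithmetic subgroup of a unipotent $\Q$-group is cocompact in the real points, hence of finite index (\cite[Thm.~2.1]{Rag72}).
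\end{proof}

\section{Inverting one prime}\label{sec:oneprime}
We keep the notation of the previous section, with $S=S_\infty\cup\{v\}$.

\begin{theorem}\label{thm:oneprime}
If $\Lambda<\Gamma_0$ is infinite and commensurated by $\Gamma$, then $\Lambda$ has finite index in $\Gamma_0$.
\end{theorem}

Let $H$ be the closure of the diagonal image of $\Gamma$ in $(\Gamma\dq\Lambda)\times\bG(K_v)$. It is a second countable t.d.l.c.\ group, and we identify $\Gamma$ with a dense subgroup of it. Let
$$\rho:H\to\bG(K_v)$$
be the second projection, and let $N=\ker\rho$. The open subgroup $H_0=\rho^{-1}(\bG(\cO_v))$ satisfies $\Gamma\cap H_0=\Gamma_0$. The stabiliser in $H_0$ of the trivial coset of $\Gamma/\Lambda$ is a compact open subgroup $V$ with $\Gamma\cap V=\Lambda$. Our goal is to prove that $N$ is compact.

Let $L^\pm$ be the closure of $\Gamma^\pm$ in $H$, and set $C^\pm=L^\pm\cap N$. These groups are normalised by $a$. Let $W^\pm$ be the closure of the contraction group of $a^{\pm1}$ in $H$.

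\begin{lem}\label{lem:lifts}
\begin{enumerate}[label=(\roman*)]
\item The groups $C^\pm$ are compact, and $\rho:L^\pm\to\bU^\pm(K_v)$ is surjective and open.
\item We have $L^\pm\subset W^\pm C^\pm$. In particular, $\rho(W^\pm)\supset\bU^\pm(K_v)$.
\item The map $\rho$ is surjective and open, and $N$ is compactly generated.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The group $L^\pm\cap H_0$ is open in $L^\pm$, so it is the closure of $\Gamma^\pm\cap H_0=\Delta^\pm$. By Proposition \ref{prop:unip} it is compact, and it contains $C^\pm$. Its image is the closure of $\Delta^\pm$ in $\bU^\pm(K_v)$, which is open by strong approximation. Since $\rho(L^\pm)$ is normalised by $a$, which expands this open subgroup in one direction of time, we get $\rho(L^\pm)=\bU^\pm(K_v)$. A continuous surjective homomorphism between second countable locally compact groups is open.

(ii) By (i), $a^{\pm1}$ contracts $L^\pm/C^\pm\simeq\bU^\pm(K_v)$. Apply Lemma \ref{lem:con}(ii).

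(iii) By (i) and \ref{A:local}, $\rho$ is surjective, hence open. So $N$ is cocompact in $H_0$. The group $H_0$ is generated by $V$ and the finitely generated group $\Gamma_0$. A closed cocompact subgroup of a compactly generated locally compact group is compactly generated.
\end{proof}

Here is the version of Mautner's lemma that we need. It plays the role of \cite[Lemma 3.2]{Dumas}.

\begin{lem}\label{lem:mautner}
Let $g\in H$ be such that $\{a^nga^{-n}\mid n\in\Z\}$ is relatively compact. Then $g$ normalises $W^+$ and $W^-$.
\end{lem}
\begin{proof}
Let $x\in\con(a)$, and set $g_n=a^nga^{-n}$ and $x_n=a^nxa^{-n}$. Since $x_n\to1$ and $g_n$ stays in a compact set, $a^n(gxg^{-1})a^{-n}=g_nx_ng_n^{-1}$ tends to $1$. The same holds with $g^{-1}$ in place of $g$, and with $a^{-1}$ in place of $a$.
\end{proof}

The next lemma produces many such elements. For a group element $\gamma$, it uses a torus which lies both in $\gamma\bP^+\gamma^{-1}$ and in $\bP^-$, as in \cite{Serre}.

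\begin{lem}\label{lem:serre}
Let $\gamma\in\Gamma$ lie in the big cell, and write $\gamma=u_-zu_+$ with $u_\pm\in\bU^\pm(K)$ and $z\in\mathbf Z(K)$. Let $w_\pm\in L^\pm$ satisfy $\rho(w_\pm)=u_\pm$, and set $g=w_-^{-1}\gamma w_+^{-1}\in H$. Then $\{a^nga^{-n}\mid n\in\Z\}$ is relatively compact.
\end{lem}
\begin{proof}
Since $\bG(K)$ commensurates $\Gamma$, there is $k\geq1$ such that for all $n\in k\Z$, the elements
$$b_n^+=u_+^{-1}a^nu_+\qquad\textrm{and}\qquad b_n^-=u_-a^nu_-^{-1}$$
of $\bG(K)$ belong to $\Gamma$. Then $b_n^\pm\in\Gamma^\pm a^n$. As $z$ commutes with $a$, we have
\begin{equation}\label{eq:serre}
\gamma\,b_n^+\gamma^{-1}=b_n^-.
\end{equation}
This is an identity in $\Gamma$, so it holds in $H$.

The elements $w_+b_n^+w_+^{-1}a^{-n}$ and $w_-^{-1}b_n^-w_-a^{-n}$ of $H$ belong to $L^+$ and $L^-$ respectively, and $\rho$ maps both to $1$. So there are $c_n^\pm\in C^\pm$ such that
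$$w_+b_n^+w_+^{-1}=c_n^+a^n\qquad\textrm{and}\qquad w_-^{-1}b_n^-w_-=c_n^-a^n.$$
Now \eqref{eq:serre} reads $g\,c_n^+a^ng^{-1}=c_n^-a^n$, that is,
$$a^nga^{-n}=(c_n^-)^{-1}g\,c_n^+\in C^-gC^+.$$
The set $C^-gC^+$ is compact. This holds for all $n\in k\Z$, and the lemma follows by conjugating by $1,a,\dots,a^{k-1}$.
\end{proof}

\begin{prop}\label{prop:normalises}
The group $N$ normalises $W^+$ and $W^-$.
\end{prop}
\begin{proof}
Let $x\in N$, and let $(\gamma_i)$ be a sequence in $\Gamma$ which converges to $x$ in $H$. Then $\gamma_i\to1$ in $\bG(K_v)$. For large $i$, $\gamma_i$ lies in the big cell, and its components $u_{i,\pm}\in\bU^\pm(K)$ tend to $1$ in $\bU^\pm(K_v)$. By Lemma \ref{lem:lifts}(i), they have lifts $w_{i,\pm}\in L^\pm$ which tend to $1$ in $H$. Hence $g_i=w_{i,-}^{-1}\gamma_iw_{i,+}^{-1}$ converges to $x$. By Lemmas \ref{lem:serre} and \ref{lem:mautner}, each $g_i$ normalises $W^\pm$. The normaliser of a closed subgroup is closed, so $x$ normalises $W^\pm$ too.
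\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:oneprime}]
By Proposition \ref{prop:normalises}, $N\cap W^\pm$ is a closed normal subgroup of $N$ which contains the commutators $[N,W^\pm]$. By Lemma \ref{lem:con}(i), it is locally elliptic. Thus it lies in $R=\Rad(N)$, which is a closed normal subgroup of $H$.

Set $\overline H=H/R$ and $\overline N=N/R$, and let $J$ be the closed subgroup of $\overline H$ generated by the images of $W^+$ and $W^-$. We have just seen that $J$ centralises $\overline N$. By Lemma \ref{lem:lifts}(ii) and \ref{A:local}, $J$ maps onto $\bG(K_v)$. So $\overline H=J\overline N$, the subgroup $J$ is normal, the subgroup $A=J\cap\overline N$ is central in $\overline H$, and $J/A\simeq\bG(K_v)$.\medskip

We first show that $A$ is trivial. A compact subgroup of $A$ is normal in $\overline N$, and it is trivial since $\Rad(\overline N)$ is. So $A$ is a discrete torsion-free abelian group. If it is not trivial, there is a nonzero homomorphism $\chi:A\to\R$.

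The map $J\to\bG(K_v)$ is a local homeomorphism. Since $\bG(K_v)$ is the disjoint union of the cosets of an arbitrarily small open subgroup, this map has a continuous section $\sigma$. By \ref{A:h2}, there is a continuous function $\psi:\bG(K_v)\to\R$ such that
$$\chi\left(\sigma(g)\sigma(h)\sigma(gh)^{-1}\right)=\psi(g)+\psi(h)-\psi(gh).$$
Then $x\sigma(g)\mapsto\chi(x)+\psi(g)$, for $x\in A$ and $g\in\bG(K_v)$, is a continuous homomorphism $J\to\R$ extending $\chi$. It vanishes on the images of $W^\pm$, because every element of $W^\pm$ lies in a compact subgroup. So it vanishes on $J$, a contradiction. Hence $A$ is trivial and $\overline N\simeq\overline H/J$.\medskip

Next we show that $\overline H/J$ is compact. Let $q:H\to\overline H/J$ be the quotient map, let $V'$ be a compact open subgroup of $\overline H/J$, and set $\Theta=\Gamma\cap q^{-1}(V')$. By Lemma \ref{lem:lifts}(ii), $q(L^+)=q(C^+)$ is compact, so $\Theta$ contains a finite index subgroup of $\Gamma^+$. Since $q(V)$ is compact, $\Theta$ also contains a finite index subgroup of $\Lambda$, which is Zariski dense. By Corollary \ref{coro:RV}, $\Theta$ has finite index in $\Gamma$. As $q(\Gamma)$ is dense, $V'$ has finite index in $\overline H/J$.\medskip

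Thus $\overline N$ is compact. Since $\Rad(\overline N)$ is trivial, $\overline N$ is trivial and $N=R$ is locally elliptic. But $N$ is compactly generated by Lemma \ref{lem:lifts}(iii), so it is compact. Then $H_0$ is compact, and $[\Gamma_0:\Lambda]\leq[H_0:V]<+\infty$.
\end{proof}

\section{\texorpdfstring{$S$}{S}-arithmetic groups over number fields}
We can now prove the two results of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:comm}]
We may assume that $\bU=\bU^+$ and that $S=S_\infty\cup\{v\}$ for a finite place $v$. The commensurator of $\Lambda$ in $\bG(K)$ contains $\Lambda$, so it is Zariski dense. By Corollary \ref{coro:RV}, it contains a finite index subgroup $\Gamma$ of $\bG(\cO_S)$. The group $\Lambda\cap\Gamma_0$ is commensurated by $\Gamma$, as an intersection of two such subgroups. It is infinite by Lemma \ref{lem:integral}. By Theorem \ref{thm:oneprime}, it has finite index in $\Gamma_0$.
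\end{proof}

The last step is essentially \cite[Lemma 2.8]{LZ}. We give a proof which allows $S$ to be infinite.

\begin{lem}\label{lem:overgroups}
Let $\Gamma$ be $S$-arithmetic. If a subgroup $\Lambda$ of $\Gamma$ contains a finite index subgroup of $\bG(\cO)$, then $\Lambda$ is $S'$-arithmetic for some $S_\infty\subset S'\subset S$.
\end{lem}
\begin{proof}
For a set $T$ of finite places, let $G_T$ be the restricted product of the groups $\bG(K_w)$, $w\in T$. Let $\Omega$ be the closure of $\Lambda$ in $G_{S\setminus S_\infty}$. It is open by strong approximation. By \ref{A:local}, its projection $\Omega_w$ to $\bG(K_w)$ is either compact or equal to $\bG(K_w)$. Let $T$ be the set of places of the second kind, and set $S'=S_\infty\cup T$.

For $w\in T$, the group $\Omega\cap\bG(K_w)$ is open and normal in $\bG(K_w)$, so it is all of $\bG(K_w)$. Hence $\Omega\supset G_T$. For almost all $w\in S\setminus S'$, the compact group $\Omega_w$ contains $\bG(\cO_w)$, and is therefore equal to it. Thus $\Omega$ is the product of $G_T$ and a compact open subgroup of $G_{S\setminus S'}$. It follows that $\Gamma\cap\Omega$ is $S'$-arithmetic.

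Let $M$ be a compact open subgroup of $\Omega$. Then $\Omega=\Lambda M$, so $\Gamma\cap\Omega=\Lambda(\Gamma\cap M)$. The group $\Gamma\cap M$ is commensurable with $\bG(\cO)$, so it is covered by finitely many cosets $\Lambda\gamma$. Hence $\Lambda$ has finite index in $\Gamma\cap\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Lambda$ be an infinite commensurated subgroup of the $S$-arithmetic group $\Gamma$. It is Zariski dense by Lemma \ref{lem:dense}. If $S$ contains a finite place, we conclude by Theorem \ref{thm:comm} and Lemma \ref{lem:overgroups}.

The case $S=S_\infty$ is the one treated in \cite{SVW}, and their argument is as follows. We may replace $\Gamma$ and $\Lambda$ by their intersections with $\bG(\cO)$. By Lemma \ref{lem:bounded}, $\Delta^+$ normalises a subgroup $\Lambda'$ of $\Gamma$ commensurable with $\Lambda$. The group $\Lambda'\Delta^+$ has finite index in $\Gamma$ by Corollary \ref{coro:RV}, and so does its normal subgroup $\Lambda'$ by \ref{A:nst}.
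\end{proof}

\section{Commensurators and totally disconnected targets}\label{sec:appl}
For $SL_2$ over $\Q$, the hypothesis of Theorem \ref{thm:comm} has a simple group theoretic form. It gives the following case of the Greenberg--Shalom question.

\begin{coro}
Let $\Lambda<SL_2(\Q)$ be discrete and non-elementary in $SL_2(\R)$. If the commensurator of $\Lambda$ in $SL_2(\Q)$ contains a solvable subgroup which is not virtually abelian, then $\Lambda$ is commensurable with $SL_2(\Z)$.
\end{coro}
\begin{proof}
A finite index subgroup $\Sigma$ of this solvable group has a connected, solvable, non-abelian Zariski closure. This closure is a Borel subgroup defined over $\Q$. Let $\bU$ be its unipotent radical, and identify $\bU(\Q)$ with $\Q$. Then $\Sigma$ contains a nonzero $x\in\bU(\Q)$, and an element which acts on $\bU(\Q)$ by multiplication by a rational number $t^2\neq1$. So it contains $x\Z[t^2,t^{-2}]$, and hence $x\Z[1/p]$ for some prime $p$. The latter group is commensurable with $\bU(\Z[1/p])$. Since $\Lambda$ is Zariski dense, Theorem \ref{thm:comm} shows that it contains a finite index subgroup of $SL_2(\Z)$. This subgroup is a lattice in $SL_2(\R)$, so it has finite index in the discrete group $\Lambda$.
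\end{proof}

As observed in \cite{SW,SVW}, a description of the commensurated subgroups also constrains homomorphisms to t.d.l.c.\ groups.

\begin{coro}
Let $\bG$ be $K$-isotropic, let $S$ be finite with $\rank_S\bG\geq2$, and let $\Gamma$ be $S$-arithmetic. Let $\varphi:\Gamma\to H$ be a homomorphism with dense image to a t.d.l.c.\ group. Then one of the following holds:
\begin{itemize}
\item $H$ is discrete and $\ker\varphi$ is finite;
\item there is a set $T\subset S\setminus S_\infty$ such that the quotient of $H$ by a compact normal subgroup is isomorphic to the quotient of $G_T=\prod_{w\in T}\bG(K_w)$ by its centre.
\end{itemize}
\end{coro}
\begin{proof}
Let $V$ be a compact open subgroup of $H$. The group $\Lambda=\varphi^{-1}(V)$ is commensurated by $\Gamma$, and $\varphi(\Lambda)$ is dense in $V$. If $\Lambda$ is finite, we are in the first case.

Otherwise, $\Lambda$ is $S'$-arithmetic by Theorem \ref{thm:main}. Set $T=S\setminus S'$ and $M=\prod_{w\in T}\bG(\cO_w)$, and let $F$ be the closure of the diagonal image of $\Gamma$ in $H\times G_T$. The preimages of $V\times G_T$ and $H\times M$ in $\Gamma$ are commensurable. So both are commensurable with the preimage of the compact group $V\times M$, and the open subgroups $F\cap(V\times G_T)$ and $F\cap(H\times M)$ of $F$ are compact. Thus the projections $F\to H$ and $F\to G_T$ are proper. They have dense image, the second one by \ref{A:basic} and \ref{A:local}. Hence they are quotient maps with compact kernels.

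A compact normal subgroup of $G_T$ is central. So the preimage in $F$ of the finite centre of $G_T$ is a compact normal subgroup containing both kernels. Its image in $H$ is the required subgroup.
\end{proof}

\begin{remark}
For $\Gamma=SL_2(\Z[1/p])$, this says that a t.d.l.c.\ group containing a dense image of $\Gamma$ is discrete, compact, or an extension of $PSL_2(\Q_p)$ by a compact group. All three cases occur.
\end{remark}

\end{document}
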